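# Asymptotic normality of maximum likelihood estimators and posteriors in log-Gaussian Cox processes and spatial generalized linear mixed models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Log-Gaussian Cox processes and spatial generalized linear mixed models are usually fitted through their likelihood, but the large-sample theory of that likelihood has been missing. We prove that, as the domain grows, the global maximum likelihood estimator is consistent, asymptotically normal and efficient. The posterior satisfies an almost sure Bernstein–von Mises theorem, and the usual confidence and credible sets have correct asymptotic coverage. We allow any spatial dimension, irregular designs, covariates, and Poisson or binomial observations. The latent field need not be Markov or stationary, and its covariance need only decay like $r^{-d-\epsilon}$. The main tool is a deterministic bound on the third derivatives of a Gaussian integral with convex site potentials, valid at any strength of dependence.

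## 1. Introduction

Spatial counts, proportions and point patterns are routinely modelled by placing a Gaussian random field inside a link function. This gives geostatistical generalized linear mixed models (Diggle et al., 1998), latent process models for count time series (Zeger, 1988), and log-Gaussian Cox processes (Møller et al., 1998). Their regression and covariance parameters are commonly estimated from the likelihood or from a posterior (Rue et al., 2009).

When the field is observed directly, Mardia and Marshall (1984) proved increasing-domain asymptotic normality of the maximum likelihood estimator (MLE). To our knowledge, the corresponding problem for a field observed through Poisson or binomial data has remained open. The likelihood is then an integral whose dimension grows with the sample, and is infinite for a Cox process. It does not factor over observations, and in space there is no filtering recursion. Existing spatial theory therefore concerns substitutes, such as composite likelihood and minimum contrast.

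In this article we solve the problem for short-range fields. We set up the model (Section 2) and give deterministic derivative bounds (Section 3). We then obtain asymptotic normality and the Laplace approximation (Section 4) and coverage (Section 5), and verify the conditions in standard examples (Section 6). Section 7 discusses previous work. The longer proofs are in Sections S1–S4.

### 1.1 Novelty and overview of the results

Our starting point is an idea of Miller (2021). He treats a normalized log-likelihood as a deterministic sequence of functions, and shows that a uniform bound on third derivatives does most of the work in a Bernstein–von Mises theorem. Probability enters only afterwards.

In his examples the bound comes from an explicit formula. Here the third derivative contains a third cumulant of a sum of $n$ dependent terms, under the conditional law of the field. Concentration inequalities for log-concave measures bound this cumulant by order $n^{3/2}$. That is exactly too weak to give a quadratic expansion at distance $n^{-1/2}$.

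Theorem 3 gives order $n$ instead, with a constant that is polynomial in the local size of the data. It also shows that each part of the domain has limited influence on the observed information. The statistical results then follow from standard concentration inequalities. In particular, we need no mixing condition and no central limit theorem for dependent variables.

## 2. Model and conditions

A *cell* is a cube $z+[0,1)^d$ with $z\in\mathbb Z^d$. A *configuration* is a finite sum of unit point masses, and $|y|$ is its total mass. Let $\Theta\subset\mathbb R^p$ be compact and convex, and let the true value $\theta_0$ be an interior point.

For each $n$ we are given a finite measure $\nu$ on $\mathbb R^d$ and a jointly measurable Gaussian field $\eta$ with mean $m_\theta(s)$ and covariance $C_\theta(s,t)$. All of these may depend on $n$. We observe a configuration $Y$ under one of two schemes.

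- **Poisson.** Given $\eta$, $Y$ is a Poisson process with intensity $e^{\eta(s)}\nu(ds)$. Put $\kappa(x)=e^x$.
- **Binomial.** Here $\nu=\sum_iN_i\delta_{s_i}$, with distinct sites $s_i$ and positive integers $N_i$. Given $\eta$, the counts $Y\{s_i\}$ are independent and binomial, with $N_i$ trials and log-odds $\eta(s_i)$. Put $\kappa(x)=\log(1+e^x)$.

The Poisson scheme gives a log-Gaussian Cox process when $\nu$ is Lebesgue measure on a window. It gives a Poisson mixed model when $\nu$ is atomic. In both schemes, the law $P_\theta$ of $Y$ has density
$$L_n(\theta)=\mathrm E_\theta\exp\Big(\int\eta\,dy-\int\kappa(\eta)\,d\nu\Big)$$
with respect to a measure that does not depend on $\theta$. Write $\ell_n=\log L_n$, and let $I_n(\theta)=\mathrm{Cov}_\theta(\ell_n'(\theta))$ be the Fisher information. Primes denote derivatives, and $\partial^\gamma$ is a partial derivative in $\theta$.

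**Condition 1.** There are constants $A\ge1$ and $\epsilon\in(0,1]$, and a bounded open convex set $\Theta_1\supset\Theta$, such that for all $n$:

1. $\nu$ is carried by at most $n$ cells, each of mass at most $A$;
2. $m_\theta$ and $C_\theta$ have continuous third derivatives in $\theta\in\Theta_1$, and for $|\gamma|\le3$,
$$|\partial^\gamma m_\theta(s)|\le A,\qquad|\partial^\gamma C_\theta(s,t)|\le A(1+|s-t|)^{-d-\epsilon}.\tag{2.1}$$

The constant $A$ is arbitrary, so the dependence need not be weak. We require no nugget and no lower bound on the eigenvalues of $C_\theta$.

For identifiability we use correlation functions. Let $y^{[j]}$ be the measure that counts ordered $j$-tuples of distinct points of $y$, a point of multiplicity $r$ being treated as $r$ points. Fix $R>0$. Let $\mu_j$ be $\nu^{\otimes j}$ in the Poisson scheme and $\nu^{[j]}$ in the binomial scheme, restricted to tuples of diameter at most $R$. On those tuples, $\mathrm E_\theta Y^{[j]}$ has $\mu_j$-density
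$$\rho_{j,\theta}(s_1,\dots,s_j)=\mathrm E_\theta\prod_{l=1}^j\kappa'(\eta(s_l)).$$

**Condition 2.** There are $k\in\mathbb N$, $R>0$ and $c_0>0$ such that, for all large $n$ and all $\theta\in\Theta$,
$$\Delta_n(\theta):=\sum_{j=1}^k\int(\rho_{j,\theta}-\rho_{j,\theta_0})^2\,d\mu_j\ \ge\ c_0\,n\,|\theta-\theta_0|^2.$$

Section 6 reduces this to conditions on the mean and covariance of $\eta$.

## 3. Derivative bounds

The first theorem involves no model for the data.

**Theorem 3.** Let $s_1,\dots,s_N\in\mathbb R^d$, not necessarily distinct. Let $\eta\sim\mathcal N(m_\theta,C_\theta)$ in $\mathbb R^N$, where the entries of $m_\theta$ and $C_\theta$ satisfy part 2 of Condition 1 at these sites. Let $V_1,\dots,V_N$ be smooth convex functions on $\mathbb R$ with $|V_i^{(r)}|\le a_i$ for $1\le r\le7$, where $a_i>0$. Suppose that the $a_i$ of the sites in any one cell sum to at most $K$, where $K\ge2$. Put
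$$V(\eta)=\sum_iV_i(\eta_i),\qquad F(\theta)=\log\mathrm E_\theta e^{-V(\eta)},\qquad\langle f\rangle_\theta=e^{-F(\theta)}\,\mathrm E_\theta\big[f\,e^{-V(\eta)}\big].$$
There is a constant $b$, depending only on $A,\epsilon,d,p$, such that on $\Theta_1$:

1. $|\partial^\gamma F|\le K^b\sum_ia_i$ for $1\le|\gamma|\le3$;
2. $|\partial^\gamma\langle U(\eta_i)\rangle_\theta|\le K^b$ for $1\le|\gamma|\le2$, every $i$, and every smooth $U$ with $|U^{(r)}|\le1$ for $1\le r\le6$.

See Section S1 for the proof. Because the bounds do not depend on $N$, they pass to a continuum of sites. Because they are polynomial in $K$, they survive a truncation of the Poisson link.

We often use the Gaussian interpolation identity. If a dot denotes a derivative in one parameter, and $f$ is smooth with derivatives of at most exponential growth, then
$$\frac{d}{d\theta}\mathrm E f(\eta)=\sum_j\dot m_j\,\mathrm E\,\partial_jf(\eta)+\frac12\sum_{j,l}\dot C_{jl}\,\mathrm E\,\partial_{jl}f(\eta).\tag{3.1}$$

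For binomial data no truncation is needed, and we obtain a result that does not assume the model is correct.

**Theorem 4.** Assume Condition 1 in the binomial scheme, and take any sequence of data sets. Then $f_n=-\ell_n/n$ has uniformly bounded derivatives of orders one to three.

Suppose that $f_n\to f$ pointwise on $\Theta$, that $f$ has a unique minimizer $\theta_*$ in the interior of $\Theta$, and that $f''(\theta_*)$ is positive definite. Let the prior density be continuous and positive at $\theta_*$. Then there are points $\theta_n\to\theta_*$ such that the posterior law of $\sqrt n(\theta-\theta_n)$ tends to $\mathcal N(0,f''(\theta_*)^{-1})$ in total variation.

**Proof.** Apply Theorem 3 to $V_i(x)=N_i\kappa(x)-y_ix$, with $a_i$ a constant multiple of $N_i$. This gives the derivative bounds.

Miller (2021, Theorem 5) proves the conclusion from pointwise convergence, bounded third derivatives, the stated Hessian and prior conditions, and a separation condition. The latter asks for a compact neighborhood $B$ of $\theta_*$ on which $\theta_*$ is the only minimizer, with $\liminf_n\inf_{\Theta\setminus B}f_n>f(\theta_*)$. It holds because the $f_n$ are equi-Lipschitz and so converge uniformly. ∎

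## 4. Asymptotic normality and the Laplace approximation

From now on $Y\sim P_{\theta_0}$ unless stated otherwise. An event holds *with overwhelming probability* if its complement has probability $O(n^{-q})$ for every $q$. By the Borel–Cantelli lemma it then holds almost surely for all large $n$, however the data sets for different $n$ are coupled.

Write $I_n=I_n(\theta_0)$ and define
$$S_n=I_n^{-1/2}\ell_n'(\theta_0),\qquad\varphi_n(\theta)=\exp\Big((\theta-\theta_0)^{\mathsf T}\ell_n'(\theta_0)-\tfrac12(\theta-\theta_0)^{\mathsf T}I_n(\theta-\theta_0)\Big).$$

**Theorem 5.** Assume Conditions 1 and 2. For large $n$, the eigenvalues of $I_n$ lie between $cn$ and $n^{1+o(1)}$, for some $c>0$. For all $\delta,q>0$, with overwhelming probability,
$$\Big|\frac{L_n(\theta)}{L_n(\theta_0)}-\varphi_n(\theta)\Big|\le n^{-1/2+\delta}\varphi_n(\theta)+n^{-q}\qquad\text{for all }\theta\in\Theta.\tag{4.1}$$
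Moreover, $S_n\to\mathcal N(0,\mathrm{Id})$ in distribution.

Thus the likelihood is close to a Gaussian curve on the whole parameter space, and the model is locally asymptotically normal. Let $\hat\theta_n$ be any measurable maximizer of $L_n$ over $\Theta$, and let $J_n=-\ell_n''(\hat\theta_n)$.

**Theorem 6.** Assume Conditions 1 and 2. Let $\pi$ be a probability density on $\Theta$ that is continuous and positive at $\theta_0$. The following hold almost surely.

1. For every $\delta>0$, $|\hat\theta_n-\theta_0|=O(n^{-1/2+\delta})$ and $|I_n^{1/2}(\hat\theta_n-\theta_0)-S_n|=O(n^{-1/2+\delta})$.
2. $I_n^{-1/2}J_nI_n^{-1/2}\to\mathrm{Id}$.
3. The total variation distance between the posterior and $\mathcal N(\hat\theta_n,I_n^{-1})$ tends to zero.
4. $\int L_n\pi\,d\theta\sim L_n(\hat\theta_n)\,\pi(\theta_0)\,(2\pi)^{p/2}(\det I_n)^{-1/2}$.

Consequently,
$$I_n^{1/2}(\hat\theta_n-\theta_0)\to\mathcal N(0,\mathrm{Id})\quad\text{in distribution}.$$

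See Section S4 for both proofs. Part 1 and local asymptotic normality show that the MLE is regular and attains the bound of the convolution theorem (van der Vaart, 1998, Chapter 8). We do not require $I_n/n$ to converge, and for irregular designs it need not.

## 5. Coverage

Let $\chi^2_{p,\rho}$ be the $\rho$-quantile of the chi-squared law with $p$ degrees of freedom.

**Theorem 7.** Under the assumptions of Theorem 6, each of the following sets has coverage probability tending to $\rho\in(0,1)$:

1. the ellipsoid $\{\theta:(\theta-\hat\theta_n)^{\mathsf T}J_n(\theta-\hat\theta_n)\le\chi^2_{p,\rho}\}$;
2. the region $\{\theta:2\ell_n(\hat\theta_n)-2\ell_n(\theta)\le\chi^2_{p,\rho}\}$;
3. the equal-tailed credible interval of level $\rho$ for $u^{\mathsf T}\theta$, for any fixed $u\ne0$.

**Proof.** By (4.1) and Theorem 6, the statistics in parts 1 and 2 equal $|S_n|^2+o_P(1)$ at $\theta_0$.

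For part 3, put $\sigma_n^2=u^{\mathsf T}I_n^{-1}u$. By Theorem 6(3), the endpoints are $u^{\mathsf T}\hat\theta_n\pm\sigma_n(z+o(1))$, where $z$ is the standard normal $(1+\rho)/2$-quantile. Finally, $u^{\mathsf T}(\hat\theta_n-\theta_0)/\sigma_n$ is asymptotically standard normal. ∎

## 6. Applications

In this section $\theta=(\beta,\phi)$, the mean is $m_\theta(s)=x(s)^{\mathsf T}\beta$ with bounded covariates $x$, and $C_\theta=C_\phi$. The letter $c$ denotes positive constants that do not depend on $n$.

**Proposition 8.** Assume Condition 1, and suppose that for all large $n$ and all $\phi$,
$$\int xx^{\mathsf T}d\nu\succeq cn\,\mathrm{Id},\qquad\iint_{|s-t|\le R}(C_\phi-C_{\phi_0})^2\,d\nu\,d\nu\ge cn|\phi-\phi_0|^2.\tag{6.1}$$
Then Condition 2 holds with $k=2$ in each of these cases:

1. the Poisson scheme;
2. the binomial scheme, if $C_\phi(s,s)$ does not depend on $\phi$;
3. the binomial scheme, if all $N_i\ge2$ and $C_\phi(s,s)\ge c$.

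**Proof.** Write $[f]=f_\theta-f_{\theta_0}$ and $v(s)=C(s,s)$. We show that
$$|[m](s)|\le c\big(|[\rho_1](s)|+|[v](s)|\big),\qquad\iint_{|s-t|\le R}[C]^2\,d\nu\,d\nu\le c\Delta_n(\theta).\tag{6.2}$$
The second bound and (6.1) give $n|\phi-\phi_0|^2\le c\Delta_n$. Since $|[v]|\le c|\phi-\phi_0|$, the first bound then gives $n|\beta-\beta_0|^2\le c\Delta_n$.

In case 1,
$$\log\rho_1=m+v/2,\qquad\log\rho_2(s,t)=\log\rho_1(s)+\log\rho_1(t)+C(s,t).$$
All these quantities are bounded, so (6.2) follows.

In the binomial scheme, integrate (3.1) along the segment joining the two mean–covariance pairs. For $s\ne t$ this gives
$$[\rho_1](s)=e_1[m](s)+O(|[v](s)|),$$
$$[\rho_2](s,t)=e_2[C](s,t)+O\big(|[m](s)|+|[m](t)|+|[v](s)|+|[v](t)|\big).$$
Here $e_1$ and $e_2$ are averages of $\mathrm E\kappa''(\eta(s))$ and $\mathrm E\kappa''(\eta(s))\kappa''(\eta(t))$, so they are bounded away from zero. It remains to prove $\int[v]^2d\nu\le c\Delta_n$, which is trivial in case 2.

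In case 3, write the two versions of $\eta(s)$ as $m+\tau\zeta$ and $m_0+\tau_0\zeta$, with $\zeta$ standard normal. Their success probabilities differ by $w(\zeta)([m]+[\tau]\zeta)$, where $w>0$ is a divided difference of $\kappa'$. Their sum $h(\zeta)$ is strictly increasing. Thus
$$[\rho_1](s)=\mathrm E\,w\,([m]+[\tau]\zeta),\qquad[\rho_2](s,s)=\mathrm E\,wh\,([m]+[\tau]\zeta).$$
The determinant of this linear system is $(\mathrm Ew)^2$ times the covariance of $\zeta$ and $h(\zeta)$ under the law tilted by $w$. It is positive and continuous on a compact set of $(m,m_0,\tau,\tau_0)$. Hence $|[v](s)|\le c(|[\rho_1](s)|+|[\rho_2](s,s)|)$. Since $\mu_2$ gives mass $N_i(N_i-1)\ge N_i$ to $(s_i,s_i)$, the claim follows. ∎

### 6.1 Log-Gaussian Cox processes

The Matérn covariance at distance $r$, with $\phi=(\tau^2,\varrho,\alpha)$, is
$$C_\phi(r)=\frac{\tau^2}{\Gamma(\alpha)}\int_0^\infty u^{\alpha-1}\exp\Big(-u-\frac{r^2}{4\varrho^2u}\Big)du.$$

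**Theorem 9.** Let $\nu$ be Lebesgue measure on any union of $n$ cells, and suppose $\int xx^{\mathsf T}d\nu\succeq cn\,\mathrm{Id}$. Let the covariance be Matérn, with variance, range and smoothness all unknown in a compact subset of $(0,\infty)^3$. Then Theorems 5–7 hold at every interior $\theta_0$.

**Proof.** Differentiating under the integral bounds each derivative of order at most three by
$$c\int_0^\infty u^{\alpha-1}(1+|\log u|)^3e^{-u-r^2/(8\varrho^2u)}du\le ce^{-r/(2\varrho)}.$$
So Condition 1 holds.

Pairs within a single cell show that the double integral in (6.1), with $R=1$, is at least $cn\|C_\phi-C_{\phi_0}\|^2$, the norm being that of $L^2(\{|h|\le1/2\})$. By compactness, it suffices to show that $\phi\mapsto C_\phi$ is injective into this space and has injective derivative.

The function $C_\phi$ and its $\phi$-derivatives are real analytic in $r>0$. We may therefore work on all of $\mathbb R^d$ and take Fourier transforms. The spectral density is $\tau^2c(\varrho,\alpha)(1+\varrho^2|\omega|^2)^{-\alpha-d/2}$, which determines $\phi$. Its logarithmic derivatives in $\phi$ are linearly independent, because $1$, $|\omega|^2/(1+\varrho^2|\omega|^2)$ and $\log(1+\varrho^2|\omega|^2)$ are. ∎

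### 6.2 Geostatistical models with irregular sites

**Theorem 10.** Let $\nu=\sum_{i=1}^nN_i\delta_{s_i}$, with $N_i\ge1$ and bounded mass per cell. Suppose that $\sum_ix(s_i)x(s_i)^{\mathsf T}\succeq cn\,\mathrm{Id}$, and that at least $cn$ pairs of sites are at distances in a fixed interval $[r_1,R]\subset(0,\infty)$. Let $C_\phi(s,t)=\tau^2e^{-|s-t|/\varrho}$, with $(\tau^2,\varrho)$ in a compact subset of $(0,\infty)^2$. Then Theorems 5–7 hold for Poisson data, for binomial data with all $N_i\ge2$, and for binary data with $\tau^2$ known.

**Proof.** Condition 1 is clear. In (6.1), the diagonal contributes at least $n(\tau^2-\tau_0^2)^2$. For each of the specified pairs, $|\varrho-\varrho_0|\le c(|C_\phi-C_{\phi_0}|+|\tau^2-\tau_0^2|)$. Thus (6.1) holds and Proposition 8 applies. ∎

## 7. Previous work

### 7.1 Asymptotics for related models

For directly observed Gaussian fields, see Mardia and Marshall (1984) and Bachoc (2014). Condition 1 is close to the decay assumption used by Bachoc. Their arguments use the closed form of the likelihood.

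For latent fields, asymptotic normality is known for composite likelihood estimators (Heagerty and Lele, 1998; Guan, 2006), two-step minimum contrast estimators (Waagepetersen and Guan, 2009), and regression estimators that ignore the latent process (Davis et al., 2000). These estimators use low-order moments and are not generally efficient.

Likelihood theory for hidden Markov models (Bickel et al., 1998; Jensen and Petersen, 1999; Douc et al., 2011) relies on a one-dimensional Markov structure. Comets and Gidas (1992) prove consistency of the MLE for partially observed Gibbs fields on a lattice. Jiang (2013, 2025) proves consistency and asymptotic normality for crossed random effects, where the number of observations per effect grows. In our setting the information about each latent value stays bounded.

Our results do not cover fixed-domain asymptotics, non-summable covariances, or parameters on the boundary. They concern the exact likelihood, rather than the approximations to the latent integral used in some software.

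### 7.2 Proof techniques

The separation into deterministic derivative bounds and a probabilistic step is due to Miller (2021). We also use his regular convergence theorem to pass derivative bounds to limits.

Studying a convex Gibbs measure through its linearized Langevin dynamics goes back to Helffer and Sjöstrand (1994) and Naddaf and Spencer (1997). Passing from an $\ell^2$ bound to an $\ell^\infty$ bound by commuting with slowly varying cutoffs follows Sjöstrand (1995); see also Jaffard (1990). Differentiating in the covariance through a Hamilton–Jacobi equation is as in Brydges and Kennedy (1987). Deducing normality of the score from stability of the Hessian is an idea of Sweeting (1980).

What we add is their combination in Theorem 3. It requires only decay of the covariance itself, allows that covariance to be singular, and has constants polynomial in $K$.

## References

Bachoc, F. (2014). Asymptotic analysis of the role of spatial sampling for covariance parameter estimation of Gaussian processes. *J. Multivariate Anal.* 125, 1–35.

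Bickel, P. J., Ritov, Y. and Rydén, T. (1998). Asymptotic normality of the maximum-likelihood estimator for general hidden Markov models. *Ann. Statist.* 26, 1614–1635.

Brydges, D. C. and Kennedy, T. (1987). Mayer expansions and the Hamilton–Jacobi equation. *J. Stat. Phys.* 48, 19–49.

Comets, F. and Gidas, B. (1992). Parameter estimation for Gibbs distributions from partially observed data. *Ann. Appl. Probab.* 2, 142–170.

Davis, R. A., Dunsmuir, W. T. M. and Wang, Y. (2000). On autocorrelation in a Poisson regression model. *Biometrika* 87, 491–505.

Diggle, P. J., Tawn, J. A. and Moyeed, R. A. (1998). Model-based geostatistics. *J. R. Stat. Soc. C* 47, 299–350.

Douc, R., Moulines, E., Olsson, J. and van Handel, R. (2011). Consistency of the maximum likelihood estimator for general hidden Markov models. *Ann. Statist.* 39, 474–513.

Guan, Y. (2006). A composite likelihood approach in fitting spatial point process models. *J. Amer. Statist. Assoc.* 101, 1502–1512.

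Heagerty, P. J. and Lele, S. R. (1998). A composite likelihood approach to binary spatial data. *J. Amer. Statist. Assoc.* 93, 1099–1111.

Helffer, B. and Sjöstrand, J. (1994). On the correlation for Kac-like models in the convex case. *J. Stat. Phys.* 74, 349–409.

Jaffard, S. (1990). Propriétés des matrices « bien localisées » près de leur diagonale et quelques applications. *Ann. Inst. H. Poincaré C* 7, 461–476.

Jensen, J. L. and Petersen, N. V. (1999). Asymptotic normality of the maximum likelihood estimator in state space models. *Ann. Statist.* 27, 514–535.

Jiang, J. (2013). The subset argument and consistency of MLE in GLMM: answer to an open problem and beyond. *Ann. Statist.* 41, 177–195.

Jiang, J. (2025). Asymptotic distribution of maximum likelihood estimator in generalized linear mixed models with crossed random effects. *Ann. Statist.* 53.

Ledoux, M. (2001). *The Concentration of Measure Phenomenon*. American Mathematical Society.

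Mardia, K. V. and Marshall, R. J. (1984). Maximum likelihood estimation of models for residual covariance in spatial regression. *Biometrika* 71, 135–146.

Miller, J. W. (2021). Asymptotic normality, concentration, and coverage of generalized posteriors. *J. Mach. Learn. Res.* 22(168), 1–53.

Møller, J., Syversveen, A. R. and Waagepetersen, R. P. (1998). Log Gaussian Cox processes. *Scand. J. Statist.* 25, 451–482.

Naddaf, A. and Spencer, T. (1997). On homogenization and scaling limit of some gradient perturbations of a massless free field. *Comm. Math. Phys.* 183, 55–84.

Rue, H., Martino, S. and Chopin, N. (2009). Approximate Bayesian inference for latent Gaussian models by using integrated nested Laplace approximations. *J. R. Stat. Soc. B* 71, 319–392.

Sjöstrand, J. (1995). Wiener type algebras of pseudodifferential operators. *Séminaire Équations aux Dérivées Partielles 1994–1995*, École Polytechnique.

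Sweeting, T. J. (1980). Uniform asymptotic normality of the maximum likelihood estimator. *Ann. Statist.* 8, 1375–1381.

van der Vaart, A. W. (1998). *Asymptotic Statistics*. Cambridge University Press.

Waagepetersen, R. and Guan, Y. (2009). Two-step estimation for inhomogeneous spatial point processes. *J. R. Stat. Soc. B* 71, 685–702.

Zeger, S. L. (1988). A regression model for time series of counts. *Biometrika* 75, 621–629.

---

# Supplementary material

The constants $c$ and $b$ may change from line to line. They do not depend on $n$, $N$, $K$, $\theta$ or the data.

## S1. Proof of the derivative bounds

In this section we use the notation of Theorem 3. Summing (2.1) cell by cell gives
$$\max_i\sum_j|\partial^\gamma C_{ij}|\,a_j\le cK,\qquad|\gamma|\le3.\tag{S1.1}$$

**Lemma 11.** Fix $\theta$. Let $D_t$ be a continuous family of diagonal matrices with $0\le(D_t)_{ii}\le a_i$. Let $\Gamma(t,u)$ be the propagator of $\dot v=-v-CD_tv$. Then for all $t\geq0$,
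$$\max_i\sum_j\int_0^t|\Gamma_{ij}(t,u)|\,du\le K^b.$$

**Proof.** Let $f$ be bounded and measurable, and let
$$\dot v=-v-CD_tv+f_t,\qquad v_0=0.\tag{S1.2}$$
It suffices to prove $\sup_t\|v_t\|_\infty\le K^b\sup_t\|f_t\|_\infty$, since the lemma then follows by choosing the signs of $f$. All suprema in $t$ are over a fixed finite interval. Put $|v|_a^2=\sum_ia_iv_i^2$.

*Step 1: an energy bound.* Write $v=v^0+w$ with $w=Cz$, where
$$\dot v^0=-v^0+f,\qquad\dot z=-z-D_tv,\qquad v^0_0=z_0=0.$$
Then $\sup_t|v^0|_a\le\sup_t|f|_a$. The energy $e=z^{\mathsf T}Cz$ satisfies
$$\tfrac12\dot e=-e-w^{\mathsf T}D_t(w+v^0)\le-e+\tfrac14|v^0|_a^2.$$
Hence $e\le\frac14\sup_t|f|_a^2$. By (S1.1), the largest eigenvalue of $C^{1/2}\mathrm{diag}(a)C^{1/2}$ is at most $cK$, so $|w|_a^2\le cKe$. Therefore
$$\sup_t|v|_a\le cK^{1/2}\sup_t|f|_a.\tag{S1.3}$$

*Step 2: localization.* Let $L\ge\sqrt d$. For $o\in\mathbb R^d$, let $\chi^o$ be the diagonal matrix with entries $\chi_i=(1-|s_i-o|/L)_+$. Define $\|v\|_*=\sup_o|\chi^ov|_a$. For any cube $B$ of side $L/\sqrt d$,
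$$\sum_{j:\,s_j\in B}a_jv_j^2\le4\|v\|_*^2.\tag{S1.4}$$

Fix $o$ and write $\chi=\chi^o$. The vector $\chi v$ solves (S1.2) with forcing $\chi f+(C\chi-\chi C)D_tv$. Put $k_{ij}=|C_{ij}||\chi_i-\chi_j|$. Since $|\chi_i-\chi_j|\le(|s_i-s_j|/L)^{\epsilon/2}$, we have $\sum_jk_{ij}a_j\le cKL^{-\epsilon/2}$. By Cauchy–Schwarz,
$$|(C\chi-\chi C)D_tv|_a^2\le cKL^{-\epsilon/2}\sum_j\Big(\sum_ia_ik_{ij}\Big)a_jv_j^2.$$

The inner sum is always at most $cK$. If $|s_j-o|\ge2L$, only sites within distance $L$ of $o$ contribute to it, and it is at most $cKL^d|s_j-o|^{-d-\epsilon}$. In either case it is at most $cK(1+|s_j-o|/L)^{-d-\epsilon}$. Tiling space by cubes of side $L/\sqrt d$ and using (S1.4), we obtain
$$|(C\chi-\chi C)D_tv|_a\le cKL^{-\epsilon/4}\|v\|_*.$$

Apply (S1.3) to $\chi v$ and take the supremum over $o$:
$$\sup_t\|v\|_*\le cK^{1/2}\sup_t\|f\|_*+cK^{3/2}L^{-\epsilon/4}\sup_t\|v\|_*.$$
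Take $L$ to be a large constant times $K^{6/\epsilon}$, so that the last term can be absorbed on the left. Since $\|f\|_*\le c(KL^d)^{1/2}\|f\|_\infty$, we get $\sup_t\|v\|_*\le K^b\sup_t\|f\|_\infty$.

*Step 3: the uniform bound.* By (S1.4) and Cauchy–Schwarz, the sum of $a_j|v_j|$ over any cell is at most $2K^{1/2}\|v\|_*$. Summing (2.1) over cells gives $\|CD_tv\|_\infty\le cK^{1/2}\|v\|_*$. Finally, (S1.2) gives
$$\sup_t\|v\|_\infty\le\sup_t\|f\|_\infty+\sup_t\|CD_tv\|_\infty.\qquad∎$$

In proving Theorem 3 we may assume that $C_\theta$ is positive definite. Otherwise, replace it by $C_\theta+\delta\,\mathrm{Id}$ and let $\delta\downarrow0$. The derivatives in question converge, by (3.1).

Introduce a shift $x\in\mathbb R^N$ and put
$$Z(x)=\mathrm E e^{-V(x+\eta)},\qquad G(x)=Z(x)^{-1}\,\mathrm E\big[U(x_i+\eta_i)e^{-V(x+\eta)}\big].$$
Below, subscripts on $\partial$ denote derivatives in $x$. Define
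$$[G]_k=\sup_x\sum_{r=1}^k\sum_{j_1,\dots,j_r}|\partial_{j_1\cdots j_r}G(x)|,\qquad\|G\|_k=\sup_x|G(x)|+[G]_k.$$

**Lemma 12.** For every $i$ and $U$ as in Theorem 3, $[G]_5\le K^b$.

**Proof.** Consider the diffusion
$$d\xi_t=-(\xi_t-x-m)\,dt-C\,\nabla V(\xi_t)\,dt+\sqrt2\,C^{1/2}dB_t,\qquad\xi_0=0.$$
In the coordinates $C^{-1/2}\xi$, this is the Langevin diffusion of a strongly convex potential. Its invariant law is that of $x+\eta$ tilted by $e^{-V}$. Solutions driven by the same Brownian motion approach each other exponentially fast. As $U$ is Lipschitz, $\mathrm EU(\xi_{t,i})\to G(x)$ for every $x$.

The noise is additive, so $\xi_t$ is smooth in $x$ path by path. For $J=(j_1,\dots,j_r)$, the derivative $\partial_J\xi_t$ solves (S1.2) with $D_t=\mathrm{diag}(V_l''(\xi_{t,l}))$ and a forcing $f^J$. For $r=1$, the forcing is the $j_1$th coordinate vector. For $r\ge2$,
$$f^J_h=-\sum_lC_{hl}\sum_{\mathcal P}V_l^{(|\mathcal P|+1)}(\xi_{t,l})\prod_{P\in\mathcal P}\partial_{J_P}\xi_{t,l}.$$
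Here $\mathcal P$ runs over the partitions of $\{1,\dots,r\}$ into at least two blocks, and $J_P=(j_e)_{e\in P}$.

We claim that $\sum_J|\partial_J\xi_{t,h}|\le K^b$ for $r\le6$, uniformly in $t$, $h$, $x$ and the path. For $r=1$ this is Lemma 11. For larger $r$, the sum over $J$ of the absolute value of each product factors over the blocks. Thus induction and (S1.1) give $\sum_J|f_h^J|\le K^b$. Inserting this in $\partial_J\xi_t=\int_0^t\Gamma(t,u)f^J_u\,du$ and using Lemma 11 proves the claim.

By the chain rule, $[\mathrm EU(\xi_{t,i})]_6\le K^b$ for all $t$. By pointwise convergence and the Arzelà–Ascoli theorem, the derivatives up to order five converge to those of $G$. ∎

**Proof of Theorem 3.** Let $G_l$ be the function $G$ with $i=l$ and $U=V_l'/a_l$. Then $\partial_l\log Z=-a_lG_l$, and $\|G_l\|_5\le K^b$ by Lemma 12.

Let a dot denote a derivative in one coordinate of $\theta$. Applying (3.1) to the numerator and denominator of $G$ gives
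$$\dot G=\sum_jH_j\,\partial_jG+\frac12\sum_{j,l}\dot C_{jl}\,\partial_{jl}G,\qquad H_j=\dot m_j-\sum_l\dot C_{jl}a_lG_l.\tag{S1.5}$$
Leibniz's rule gives, for any functions $H_j$ and any matrix $M$,
$$\Big\|\sum_jH_j\partial_jG\Big\|_k\le c\max_j\|H_j\|_k\,[G]_{k+1},\qquad\Big\|\sum_{j,l}M_{jl}\partial_{jl}G\Big\|_k\le\max_{j,l}|M_{jl}|\,[G]_{k+2}.$$

By (S1.1), $\|H_j\|_3\le K^b$. Hence (S1.5) gives $\|\partial^\gamma G\|_3\le K^b$ for $|\gamma|=1$. This applies to every $G_l$, so $\|\partial^\gamma H_j\|_3\le K^b$ as well. Differentiating (S1.5) once more in $\theta$ now gives $\|\partial^\gamma G\|_1\le K^b$ for $|\gamma|=2$. At $x=0$ this proves part 2.

For part 1, (3.1) gives
$$\frac{\dot Z}{Z}=-\sum_ja_j\Big(\dot m_jG_j+\frac12\sum_l\dot C_{jl}\,\partial_lG_j-\frac12G_j\sum_l\dot C_{jl}a_lG_l\Big).$$
By the preceding bounds and (S1.1), the bracket and its first two $\theta$-derivatives are at most $K^b$ in absolute value. Since $F=\log Z(0)$, part 1 follows. ∎

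## S2. Bounds for the likelihood

Assume Condition 1. We drop the subscript $n$ from $L$, $\ell$ and $I$, and set
$$K=\exp\big((\log n)^{2/3}\big).$$
Thus $K^b=n^{o(1)}$ for every fixed $b$. Let $\mathcal Y_n$ be the set of possible configurations with at most $K$ points in each cell.

In the Poisson scheme we compare with a model whose link grows linearly. Choose a smooth nonincreasing function $\omega$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Put
$$\psi(x)=\exp\int_0^x\omega,\qquad\lambda_0(x)=\int_{-\infty}^x\psi,\qquad\lambda(x)=K\lambda_0(x-\log K).$$
The function $\psi$ is nondecreasing and log-concave, so $\lambda$ is convex and log-concave. Also $\lambda(x)\le e^x$, with equality for $x\le\log K$. Since $\lambda_0$ is affine on $[1,\infty)$, the derivatives of orders one to seven of $\lambda$ are at most $cK$ in absolute value, and those of $\log\lambda$ are at most $c$.

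Let $\tilde P_\theta$ be the law of the Cox process with intensity $\lambda(\eta)\nu$. Its density is
$$\tilde L(\theta)=e^{\tilde\ell(\theta)}=\mathrm E_\theta\exp\Big(-\int U(\eta)\,dy-\int W(\eta)\,d\nu\Big),\qquad U=-\log\lambda,\quad W=\lambda.$$
In the binomial scheme, put $U(x)=-x$, $W=\kappa$ and $\lambda=\kappa'$. Then $\tilde L=L$ and $\tilde P_\theta=P_\theta$.

**Lemma 13.** Uniformly in $\theta\in\Theta_1$, and for every $q\geq 1$,
$$\mathrm E_\theta|Y|^q=O(n^q),\qquad P_\theta(Y\notin\mathcal Y_n)=O(n^{-q}),\qquad\|P_\theta-\tilde P_\theta\|_{\mathrm{TV}}=O(n^{-q}).$$

**Proof.** Only the Poisson scheme needs an argument. For a cell $Q$, put $\Lambda_Q=\int_Qe^\eta d\nu$. Jensen's inequality gives $\mathrm E\Lambda_Q^r\le A^re^{Ar+Ar^2/2}$ for $r\geq1$. This implies the moment bound.

Taking $r=(\log K)/A$ gives $\Pr(\Lambda_Q>K/4)\le e^{-c(\log K)^2}$. When $\Lambda_Q\le K/4$, the conditional probability that $Y(Q)>K$ is at most $e^{-cK}$. A union bound over cells proves the second claim.

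Finally, the two Poisson processes can be coupled to differ with probability at most
$$\mathrm E\int(e^\eta-\lambda(\eta))\,d\nu\le cn\,e^{-c(\log K)^2}.$$
Since $(\log K)^2=(\log n)^{4/3}$, the third claim follows. ∎

**Lemma 14.** For large $n$, the following derivatives exist on $\Theta_1$ and satisfy these bounds.

1. For every configuration $y$, the quantities $|\ell'|$, $|\ell''|$ and the Lipschitz constant of $\ell''$ are at most $(n+|y|)^b$.
2. For $y\in\mathcal Y_n$, the same three quantities for $\tilde\ell$ are at most $nK^b$.
3. If $y,\bar y\in\mathcal Y_n$ differ in only one cell, then replacing $y$ by $\bar y$ changes $\tilde\ell'$ and $\tilde\ell''$ by at most $K^b$.

**Proof.** First suppose that $\nu$ has finite support.

For part 1, put $\Lambda=\int\kappa(\eta)d\nu$. In both schemes $|\kappa^{(r)}|\le c\kappa$ for $1\le r\le6$. So (3.1) gives, for $|\gamma|\le3$,
$$|\partial^\gamma L|\le c\,\mathrm E\Big[(1+|y|+\Lambda)^6e^{\int\eta\,dy-\Lambda}\Big].$$
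Jensen's inequality gives $L\ge e^{-c(n+|y|)}$, while $\mathrm Ee^{\int\eta\,dy}\le e^{c(|y|+|y|^2)}$. Split the expectation according to whether $\Lambda$ exceeds a large constant times $(n+|y|)^2$. This gives $|\partial^\gamma L|\le c(n+|y|)^{12}L$, and part 1 follows.

For part 2, apply Theorem 3 with potential $\nu\{s\}W$ at each atom of $\nu$ and potential $U$ at each point of $y$. The weights $a_i$ sum to at most $cK$ in each cell.

For part 3, use the potentials corresponding to $y_t=(1-t)y+t\bar y$, which are convex and obey the same bounds. Then
$$\frac{d}{dt}\tilde\ell(\theta;y_t)=-\int\langle U(\eta(s))\rangle_\theta\,(\bar y-y)(ds).$$
Differentiate in $\theta$ and use Theorem 3(2). The total variation of $\bar y-y$ is at most $2K$.

Now let $\nu$ be general. In each cell $Q$ of positive mass, sample $j$ independent points from $\nu(\cdot\mid Q)$, independently of $\eta$, and give each the mass $\nu(Q)/j$. The resulting measure $\nu_j$ satisfies Condition 1.

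Fix $\theta$ and $y$. By the strong law, $\int\kappa(\eta)d\nu_j\to\int\kappa(\eta)d\nu$ almost surely, and likewise for $W$. Since $\kappa,W\ge0$, Fubini's theorem and dominated convergence show that the likelihoods computed with $\nu_j$ converge for almost every sample. Their logarithms are bounded in absolute value by $c(n+|y|)^2$, by Jensen's inequality and the Gaussian bound above. Hence the averages of these logarithms over the sample converge pointwise in $\theta$ to $\ell$ and $\tilde\ell$.

The averages satisfy all the bounds just proved. Miller (2021, Theorem 7) states that, on a bounded open convex set, pointwise convergence together with uniformly bounded continuous third derivatives implies uniform convergence of the first two derivatives. So parts 1–3 pass to the limit. ∎

Lemmas 13 and 14(1) justify differentiating $\mathrm E_\theta g(Y)$ twice under the integral whenever $g$ grows polynomially in $|y|$. Indeed, on $\{|y|\le M\}$ the ratios $L(\theta)/L(\theta_0)$ and their derivatives are bounded, and the contribution of $\{|y|>M\}$ tends to zero uniformly in $\theta$. In particular,
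$$\mathrm E_\theta\ell'(\theta)=0,\qquad\mathrm E_\theta\ell''(\theta)=-I(\theta),\qquad\nabla_\theta\mathrm E_\theta g=\mathrm{Cov}_\theta(g,\ell'(\theta)).\tag{S2.1}$$

## S3. Concentration and identifiability

Write $X\prec r_n$ if, for every $\delta>0$, $|X|\le n^\delta r_n$ with overwhelming probability. All statements under $P_\theta$ are uniform in $\theta\in\Theta$.

We use one elementary fact. Suppose $X-x_n\prec\sqrt n$ for constants $x_n$, and $\mathrm EX^4$ is polynomially bounded. Then Cauchy–Schwarz on the exceptional event shows that $|\mathrm EX-x_n|$ and the standard deviation of $X$ are at most $n^{1/2+o(1)}$.

**Lemma 15.** Let $g:\mathcal Y_n\to\mathbb R$ be measurable, and suppose that changing one cell changes $g$ by at most $K^b$. Then there is a constant $x_n=x_n(g,\theta)$ such that $g(Y)-x_n\prec\sqrt n$ under $P_\theta$, uniformly in such $g$.

**Proof.** Extend $g$ to all configurations by first emptying every cell with more than $K$ points. The bounded-difference property is preserved. By Lemma 13 we may work under $\tilde P_\theta$.

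Given $\eta$, the restrictions of $Y$ to the cells are independent. The bounded-differences inequality gives $g(Y)-\bar g(\eta)\prec\sqrt n$, where $\bar g(\eta)=\tilde{\mathrm E}[g(Y)\mid\eta]$.

The observations generated by two fields $\eta_1,\eta_2$ can be coupled so that the expected number of cells in which they differ is at most $\int|\lambda(\eta_1)-\lambda(\eta_2)|d\nu$. Hence $\bar g$ is $cK^{b+1}\sqrt n$-Lipschitz on $L^2(\nu)$. The covariance operator of $\eta$ on this space has norm at most $\sup_s\int|C_\theta(s,t)|\nu(dt)\le c$. Gaussian concentration now gives $\bar g(\eta)-\mathrm E\bar g(\eta)\prec\sqrt n$. See Ledoux (2001) for both inequalities. ∎

**Lemma 16.** Fix $q>0$. With overwhelming probability under $P_\theta$, every $\vartheta\in\Theta$ with $\max\{L(\vartheta),\tilde L(\vartheta)\}\ge n^{-q}L(\theta)$ satisfies
$$|\partial^\gamma\ell(\vartheta)-\partial^\gamma\tilde\ell(\vartheta)|\le n^{-q},\qquad|\gamma|\le2.$$

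**Proof.** On $\mathcal Y_n$, Lemma 14 shows that $\ell$, $\tilde\ell$ and their first two derivatives are $n^b$-Lipschitz, for some $b>0$. Fix $r>3(b+q)$ and an $n^{-r-b}$-net of $\Theta_1$ of polynomial size.

For each $\vartheta$ in the net,
$$\mathrm E_\theta\frac{|L(\vartheta)-\tilde L(\vartheta)|}{L(\theta)}=2\|P_\vartheta-\tilde P_\vartheta\|_{\mathrm{TV}}.$$
By Lemma 13 and Markov's inequality, with overwhelming probability $|L-\tilde L|\le n^{-2r}L(\theta)$ on the whole net.

Let $\vartheta$ be as in the statement. Within distance $2n^{-b}$ of $\vartheta$, we have $\max\{L,\tilde L\}\ge e^{-2}n^{-q}L(\theta)$. So $|\ell-\tilde\ell|\le cn^{-r}$ at the net points in that ball, and hence everywhere within distance $n^{-b}$ of $\vartheta$. Finite differences with step $h=n^{-r/3}$ bound the first two derivatives of $\ell-\tilde\ell$ at $\vartheta$ by
$$c(n^{-r}h^{-2}+n^bh)=o(n^{-q}).\qquad∎$$

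**Lemma 17.** Under $P_\theta$,
$$\ell'(\theta)\prec\sqrt n,\qquad\tilde\ell''(\theta)+I(\theta)\prec\sqrt n.$$
Moreover $|I(\theta)|\le n^{1+o(1)}$, and for $\theta,\vartheta\in\Theta$,
$$|I(\theta)-I(\vartheta)|\le n^{o(1)}\big(\sqrt n+n|\theta-\vartheta|\big).$$

**Proof.** By Lemma 14(3), Lemma 15 applies to each entry of $\tilde\ell'(\theta)$ and $\tilde\ell''(\theta)$. By Lemma 16, the same concentration holds for $\ell'(\theta)$ and $\ell''(\theta)$. These have polynomially bounded moments, so the centering constants may be replaced by the expectations in (S2.1). The bound on $|I(\theta)|$ now follows from Lemma 14(2).

For the last claim, let $g=\tilde\ell''(\vartheta)\,\mathbb 1(Y\in\mathcal Y_n)$. By Lemma 14(2) and what was just proved,
$$|\mathrm E_\theta g+I(\theta)|\le n^{o(1)}\big(\sqrt n+n|\theta-\vartheta|\big).$$
Under every $P_\theta$, each entry of $g$ and of $\ell'(\theta)$ has standard deviation at most $n^{1/2+o(1)}$. By (S2.1), the map $\theta\mapsto\mathrm E_\theta g$ is therefore $n^{1+o(1)}$-Lipschitz. Comparing its values at $\theta$ and $\vartheta$ completes the proof. ∎

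**Lemma 18.** Assume also Condition 2. Then $I(\theta_0)\succeq cn\,\mathrm{Id}$ for large $n$. For all $\delta,q>0$, with overwhelming probability under $P_{\theta_0}$,
$$L(\theta)\le n^{-q}L(\theta_0)\quad\text{for all }\theta\in\Theta\text{ with }|\theta-\theta_0|\ge n^{-1/2+\delta}.$$

**Proof.** Consider statistics $T=\sum_{j\le k}\int h_j\,dY^{[j]}$, where $|h_j|\le c$ and $h_j$ vanishes on tuples of diameter greater than $R$. Then
$$\mathrm E_\theta T=\sum_j\int h_j\rho_{j,\theta}\,d\mu_j.$$
On $\mathcal Y_n$, changing one cell changes $T$ by at most $cK^k$. So $T-\mathrm E_\theta T\prec\sqrt n$ under $P_\theta$, by Lemma 15.

We also have $\mathrm{Var}_\theta T\le cn$. To see this, split $T$ according to the cell of the first coordinate. The pieces have bounded second moments, and distant pieces are independent given $\eta$. Thus $\mathrm E\,\mathrm{Var}(T\mid\eta)\le cn$. Next, apply (3.1) while scaling the cross-covariance of two tuples from zero to its true value. This gives
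$$\Big|\mathrm{Cov}\Big(\prod_l\kappa'(\eta(s_l)),\prod_{l'}\kappa'(\eta(t_{l'}))\Big)\Big|\le c\sum_{l,l'}|C_\theta(s_l,t_{l'})|.$$
Integrating over both tuples gives $\mathrm{Var}\,\mathrm E(T\mid\eta)\le cn$.

By (3.1), the $\theta$-gradients of the $\rho_{j,\theta}$ are uniformly bounded. For a unit vector $u$, let $h_j$ be the derivative of $\rho_{j,\theta}$ at $\theta_0$ in direction $u$. Then (S2.1) and Condition 2 give
$$\mathrm{Cov}_{\theta_0}\big(T,u^{\mathsf T}\ell'(\theta_0)\big)=\sum_j\int h_j^2\,d\mu_j=\lim_{t\to0}\frac{\Delta_n(\theta_0+tu)}{t^2}\ge c_0n.$$
By Cauchy–Schwarz, $u^{\mathsf T}I(\theta_0)u\ge cn$.

Now fix $\theta$ with $|\theta-\theta_0|\ge n^{-1/2+\delta}$, and take $h_j=(\rho_{j,\theta}-\rho_{j,\theta_0})/|\theta-\theta_0|$. Then $\mathrm E_\theta T-\mathrm E_{\theta_0}T\ge c_0n^{1/2+\delta}$. Let $\mathcal R$ be the event that $T$ exceeds the midpoint of these two means. Both $P_{\theta_0}(\mathcal R)$ and $P_\theta(\mathcal R^c)$ decay faster than any power of $n$, uniformly in $\theta$. So does
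$$P_{\theta_0}\big(L(\theta)>n^{-q-1}L(\theta_0)\big)\le P_{\theta_0}(\mathcal R)+n^{q+1}P_\theta(\mathcal R^c).$$
Take a union bound over an $n^{-b}$-net of this region, and use the Lipschitz bound of Lemma 14(1) on $\mathcal Y_n$. ∎

## S4. Proofs of the asymptotic normality results

Fix a small $\delta>0$ and let $B_n=\{\theta:|\theta-\theta_0|\le n^{-1/2+\delta}\}$. By Lemmas 14(2) and 17, with overwhelming probability,
$$\sup_{\theta\in B_n}|\tilde\ell''(\theta)+I_n|\le n^{1/2+2\delta},\qquad|\ell'(\theta_0)|\le n^{1/2+\delta/2}.\tag{S4.1}$$
By Lemma 18, this implies
$$\varphi_n(\theta)\le\exp(-cn|\theta-\theta_0|^2)\qquad\text{for all }\theta\in\mathbb R^p\setminus B_n.\tag{S4.2}$$

**Proof of Theorem 5.** The eigenvalue bounds are in Lemmas 17 and 18.

Taylor's theorem, (S4.1) and Lemma 16 at $\theta_0$ give, uniformly on $B_n$,
$$\tilde L(\theta)/L(\theta_0)=\varphi_n(\theta)\big(1+O(n^{-1/2+4\delta})\big).$$
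By Lemma 16, at each $\theta$ either $L(\theta)=\tilde L(\theta)(1+O(n^{-q}))$, or both likelihoods are below $n^{-q}L(\theta_0)$. Outside $B_n$, use Lemma 18 and (S4.2). Since $\delta$ and $q$ are arbitrary, this proves (4.1).

It remains to find the limit law of $S_n$. This vector has mean zero and identity covariance, so it is tight. Fix $h\in\mathbb R^p$ and put $u_n=I_n^{-1/2}h$ and $\theta_n=\theta_0+u_n$. By (4.1), under $P_{\theta_0}$,
$$\ell(\theta_n)-\ell(\theta_0)=h^{\mathsf T}S_n-|h|^2/2+o_P(1).\tag{S4.3}$$

Under $P_{\theta_n}$, expand around $\theta_n$ instead. Lemmas 14, 16 and 17 give
$$\tilde\ell(\theta_0)-\ell(\theta_n)=-u_n^{\mathsf T}\ell'(\theta_n)-\tfrac12u_n^{\mathsf T}I(\theta_n)u_n+o_P(1).$$
The first term on the right has mean zero and variance $u_n^{\mathsf T}I(\theta_n)u_n$. This variance is $|h|^2+o(1)$ by Lemma 17, because $|u_n|=O(n^{-1/2})$. So the left side is tight under $P_{\theta_n}$. By Lemma 16, so is $\ell(\theta_0)-\ell(\theta_n)$.

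Let $X_n=L(\theta_n)/L(\theta_0)$. The identity $\mathrm E_{\theta_0}[X_n;X_n>M]=P_{\theta_n}(X_n>M)$ shows that $X_n$ is uniformly integrable under $P_{\theta_0}$. Also $\mathrm E_{\theta_0}X_n=1$. By (S4.3), every subsequential limit $S$ of $S_n$ satisfies $\mathrm Ee^{h^{\mathsf T}S}=e^{|h|^2/2}$ for all $h$. Hence $S$ is standard normal. ∎

**Proof of Theorem 6.** All the events used above hold almost surely for large $n$.

By Lemma 18, $\hat\theta_n\in B_n$. It is therefore an interior point of $\Theta$, and $\ell'(\hat\theta_n)=0$. Lemma 16 applies at both $\theta_0$ and $\hat\theta_n$. Together with (S4.1), it gives
$$0=\ell'(\theta_0)-I_n(\hat\theta_n-\theta_0)+O(n^{3\delta}),\qquad J_n=I_n+O(n^{1/2+2\delta}).$$
Since $I_n\succeq cn\,\mathrm{Id}$ and $\delta$ is arbitrary, parts 1 and 2 follow.

Next, $\varphi_n$ is $w_n$ times the density of $\mathcal N(\theta_0+I_n^{-1/2}S_n,I_n^{-1})$, where
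$$w_n=e^{|S_n|^2/2}(2\pi)^{p/2}(\det I_n)^{-1/2}\ge n^{-p}$$
for large $n$. Extend $\pi L$ by zero outside $\Theta$. Using (4.1) with $q>p$, continuity of $\pi$ at $\theta_0$, and (S4.2), we obtain
$$\int_{\mathbb R^p}\Big|\frac{\pi(\theta)L(\theta)}{L(\theta_0)}-\pi(\theta_0)\varphi_n(\theta)\Big|\,d\theta=o(w_n).$$
Thus $\int L\pi\,d\theta\sim L(\theta_0)\pi(\theta_0)w_n$, and the posterior approaches the normal law above in total variation. By part 1 its mean may be replaced by $\hat\theta_n$, which proves part 3.

Finally, (4.1) and part 1 give $L(\hat\theta_n)\sim L(\theta_0)e^{|S_n|^2/2}$, which proves part 4. The limit law of $\hat\theta_n$ follows from part 1 and Theorem 5. ∎
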